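# Anderson localization for Euclidean random matrices, random geometric graphs and quantum percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Anderson localization for Euclidean random matrices at fixed density. In every dimension, at every density, and for every bounded compactly supported Hermitian kernel $f$, the operator $(f(x-y))$ on a Poisson process has pure point spectrum at all large energies, with exponentially decaying eigenfunctions and strong dynamical localization. This includes the supercritical random geometric graph. We prove the same near both spectral edges for site and bond percolation on $\mathbb Z^d$, for every $p<1$. These graphs satisfy neither a Wegner estimate nor unique continuation, and the proof uses neither.

## 1. Introduction

### 1.1 Results

Write $|\cdot|$ for the sup norm on $\mathbb R^d$. Let $A$ be a random self-adjoint operator on $\ell^2(X)$, where $X\subset\mathbb R^d$ is locally finite. For $v\in\mathbb Z^d$, let $\chi_v$ be the projection onto the points of $v+[0,1)^d$. For $I\subset\mathbb R$, put
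$$Q_I(v,w)=\sup\{\|\chi_w\varphi(A)\chi_v\|:\ \varphi\text{ Borel},\ |\varphi|\le 1_I\}.$$
We say that $A$ is **localized in $I$** if there are constants $m,C>0$ and $\beta\in(0,1)$ such that:

* **(L1)** Almost surely, the range of $1_I(A)$ has an orthonormal basis of eigenfunctions $\psi$ with $\|\chi_v\psi\|\le C_\psi e^{-m|v|}$.
* **(L2)** $\mathbb P\big(Q_I(v,w)>e^{-m|v-w|}\big)\le Ce^{-|v-w|^\beta}$ for all $v,w$.

Since $Q_I\le1$, (L2) implies strong dynamical localization:
$$\mathbb E\sup_t\|\chi_we^{-itA}1_I(A)\chi_v\|\le C'e^{-|v-w|^\beta}.$$

**Theorem 1 (Euclidean random matrices).** Let $d\ge1$ and $\gamma>0$. Let $f:\mathbb R^d\to\mathbb C$ be bounded, measurable and supported in $[-\frac12,\frac12]^d$, with $f(-x)=\overline{f(x)}$. Let $\mathcal P$ be a Poisson process of intensity $\gamma$. Then $A=(f(x-y))_{x,y\in\mathcal P}$ is almost surely essentially self-adjoint on finitely supported vectors, and it is localized in $\{E:|E|\ge E_*\}$ for some $E_*=E_*(d,\gamma,\|f\|_\infty)<\infty$.

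By rescaling, any compact support is allowed. The indicator of a punctured ball gives the adjacency operator of the random geometric graph. For the finite matrices studied by Bordenave [4], we obtain the following.

**Corollary 2.** Let $X_1,\dots,X_n$ be independent and uniform in a cube of volume $n/\gamma_n$, where $\gamma_n\to\gamma$. Let $P_\lambda$ be the eigenprojections of $(f(X_i-X_j))_{i,j\le n}$. There are $E_*,m,C>0$ such that, for large $n$, with probability at least $1-n^{-10}$,
$$\sum_{|\lambda|\ge E_*}|P_\lambda(i,j)|\le e^{-m|X_i-X_j|}\qquad\text{whenever }|X_i-X_j|\ge(\log n)^C.$$

**Theorem 3 (quantum percolation).** Let $d\ge1$ and $0<p<1$. The adjacency operator of Bernoulli($p$) site or bond percolation on $\mathbb Z^d$ is localized in $\{E:|E|\ge 2d-\varepsilon\}$ for some $\varepsilon=\varepsilon(d,p)>0$.

These energy sets contain spectrum. In Theorem 1, $\sup_x\|A\delta_x\|=\infty$ unless $f=0$ almost everywhere. In Theorem 3, the infinite cluster, when it exists, contains arbitrarily large open cubes, so its spectrum is $[-2d,2d]$.

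We prove nothing about delocalization at other energies, about kernels of unbounded support, or about the Laplacian variant of the model in [21].

### 1.2 Previous results

Euclidean random matrices were introduced by Mézard, Parisi and Zee [21]. Bordenave [4] proved that the empirical spectral measure converges at fixed density. Localization has been studied by physical arguments [8] and, for random geometric graphs, in the recent physics paper [23]. Rigorous localization is known for Erdős–Rényi graphs [2, 14], where the proofs use the local tree structure.

Quantum percolation goes back to de Gennes, Lafore and Millot [12]. The infinite cluster carries finitely supported eigenfunctions, and the density of states has a dense set of atoms [16, 7, 22]. Lifshitz tails are known [17]. For supercritical bond percolation on $\mathbb Z^2$, the density of states has a continuous part [5]. On regular trees, Becker and Oltman [3] recently excluded absolutely continuous spectrum just above $p_c$.

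For random potentials with regular laws, localization is classical [11, 1]. For singular laws it was proved in the continuum by Bourgain and Kenig [6] (Bernoulli) and by Germinet, Hislop and Klein [13] (Poisson). The Bernoulli model on $\mathbb Z^d$ was treated by Ding and Smart [9] for $d=2$, by Li and Zhang [19] for $d=3$, and by Li, Liu and Zhang [18] for all $d$. These five proofs derive a Wegner estimate from a unique continuation principle. Finitely supported eigenfunctions rule out both for percolation and for geometric graphs.

To my knowledge, pure point spectrum was not known in any interval of the spectrum for supercritical percolation on $\mathbb Z^d$, supercritical random geometric graphs, or supercritical Euclidean random matrices, in any dimension $d\ge2$.

### 1.3 Method

At a fixed spectral parameter, we attach to each finite region an integer, its *defect*. It counts the resonances that are visible from the boundary of the region, so finitely supported eigenfunctions do not contribute. The defect is subadditive (§3). The key step is that enlarging a region lowers a positive defect with probability bounded below, uniformly in the size of the region (§4). A growth process then encloses all exceptional cells in small regions of defect zero (§5). This makes $\eta(A-E-i\eta)^{-1}$ local, uniformly in $\eta$ (§6). Such locality implies localization, whatever the regularity of the density of states (§7).

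Several ideas are borrowed. The induction on scales follows Fröhlich and Spencer [11], and the use of two independent boxes follows von Dreifus and Klein [10]. Holding Bernoulli variables in reserve comes from [6], and producing them by Poisson thinning comes from [13]. Imbrie [15] removes resonant eigenvalues one at a time using successive layers of disorder. Adaptive revealing of the disorder also appears in [20, 18].

## 2. A general theorem

Elements of $\mathbb Z^d$ are called *cells*. Two cells are *adjacent* if they are at distance $1$. A *path* is a sequence of distinct cells in which consecutive cells are adjacent. Write $\Lambda_r(v)$ for the cube of radius $r$ about $v$, and $D^+$ for the set of cells within distance $1$ of $D$.

A **system** consists of the following data.

* Independent random variables $(\xi_v)_{v\in\mathbb Z^d}$, called the *background*. Each $\xi_v$ determines a finite, possibly empty, set $V_v$ of *vertices*. Put $V_D=\bigsqcup_{v\in D}V_v$ and $V=V_{\mathbb Z^d}$.
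* A simple graph $\sim$ on $V$ and a Hermitian matrix $H$ with $|H_{xy}|\le1$, such that $H_{xy}=0$ unless $x=y$ or $x\sim y$. For $x\in V_v$ and $y\in V_w$, adjacency and $H_{xy}$ are determined by $(\xi_v,\xi_w)$, and $x\sim y$ requires $|v-w|\le1$.
* Independent *coins*, which declare each vertex open with probability $q$ and closed otherwise.

Let $A$ be the restriction of $H$ to the open vertices. In this setting $\chi_D$ is the projection onto the open vertices of $V_D$, and $\chi_v=\chi_{\{v\}}$. Let $k_D(x)$ be the number of neighbours of $x$ in $V_D$.

Fix an integer $K$ and a number $E_0\ge1$. A cell $v$ is **clean** if $|V_v|\le K$, all its vertices have degree at most $K$, and
$$\langle u,Hu\rangle+\sum_{x\in V_v}k_{\{v\}^c}(x)|u_x|^2\le(E_0-1/K)\|u\|^2\quad\text{for all }u\text{ supported in }V_v.\tag{1}$$
Otherwise it is **dirty**. This depends only on the background in $\{v\}^+$.

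**Theorem 4.** Let $a=8(4d+10)(d+2)^2$. There is $K_0(d)$ with the following property. Suppose that $K\ge K_0$, that $1/K\le q\le1-1/K$, and that every cell satisfies
$$\mathbb E|V_v|\le K,\qquad \mathbb P(v\text{ is dirty})\le K^{-a}.$$
Then $A$ is almost surely essentially self-adjoint, and it is localized in $[E_0+1/K,\infty)$. The constants $m,C,\beta$ depend only on $d$ and $K$.

*Proof of Theorem 1.* Normalize so that $|f|\le1$. Take a Poisson process of intensity $2\gamma$ as background, with $V_v$ its points in $v+[0,1)^d$. Take $q=\frac12$ and $H_{xy}=f(x-y)$. Join distinct points whose cells are equal or adjacent.

With $E_0=K+1$, the cell $v$ is clean whenever $|V_{\{v\}^+}|\le K$. For large $K$ this fails with probability at most $K^{-a}$. Apply Theorem 4 to $f$ and to $-f$. ∎

*Proof of Corollary 2.* The same argument applies to a Poisson process of intensity $\gamma_n\le2\gamma$ in the cube, with constants independent of $n$. This process has exactly $n$ points with probability at least $1/(3\sqrt n)$. Condition on that event and sum (L2) over the $O(n^2)$ pairs of cells at distance at least $(\log n)^{2/\beta}-1$. The sum in the corollary is at most $Q_I(v,w)$, where $v,w$ are the cells of $X_i,X_j$. ∎

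*Proof of Theorem 3.* For site percolation, call each site usable with probability $\sqrt p$. Let $H$ be the adjacency matrix of the usable sites, and take $q=\sqrt p$.

For bond percolation, keep each half-edge with probability $\sqrt p$, and keep an edge when both of its halves are kept. The set of half-edges kept at a site has law $q\mu+(1-q)\delta_\emptyset$, where $q=1-(1-\sqrt p)^{2d}$ and $\mu$ is that law conditioned to be nonempty. Build $H$ from independent $\mu$-distributed sets. Then $A$ has the law of the percolation operator with some isolated sites removed.

In both cases let $V=\mathbb Z^d$, let the sets $V_v$ be cubes of side $b$, and let $x\sim y$ mean $H_{xy}=1$. Except with probability $e^{-cb^d}$, a given cube contains a lattice edge $x_0y_0$ with $H_{x_0y_0}=0$. In that case, $2d\|u\|^2$ minus the left side of (1) is at least
$$|u_{x_0}|^2+|u_{y_0}|^2+\sum_{xy\ne x_0y_0}(|u_x|-|u_y|)^2\ \ge\ \frac{\|u\|^2}{db^{d+1}}.$$
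The sum is over the lattice edges of the cube. The inequality follows from Cauchy–Schwarz along a shortest lattice path from each site to $\{x_0,y_0\}$.

Take $K=3db^{d+1}$ and $E_0=2d-2/K$, with $b$ large. Theorem 4 gives localization in $[2d-1/K,\infty)$. The lower edge follows because $\mathbb Z^d$ is bipartite. ∎

The rest of the paper proves Theorem 4. We take $K_0\ge500$ sufficiently large in terms of $d$, and put
$$\theta=K^{-4}.$$

**Self-adjointness.** Cells at mutual distance at least $3$ are dirty independently. A dirty path of $n$ cells from a given cell therefore has probability at most $3^{dn}K^{-an/5^d}$, so all connected dirty sets are almost surely finite. The entries of $A$ that involve a clean cell form a bounded operator, and the other entries form a direct sum of finite matrices. Hence $A$ is essentially self-adjoint on finitely supported vectors.

Emptying all cells outside a finite set $\Lambda$ gives a *finite system*, with operator $A_\Lambda$. It satisfies the same hypotheses, since clean cells stay clean and empty cells are clean. As $\Lambda\uparrow\mathbb Z^d$, $A_\Lambda$ converges to $A$ on a core, hence in the strong resolvent sense.

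## 3. Flux and defect

In §§3–5 the system is finite, and $z\in\mathbb C$ is fixed with $\operatorname{Re}z\ge E_0$. In particular $|z|\ge1$. For $u\in\mathbb C^V$, write $\|u\|_D^2=\sum_{x\in V_D}|u_x|^2$.

We say that $u$ **solves on $D$** if $(Hu)_x=zu_x$ at every open $x\in V_D$ and $u_x=0$ at every closed $x\in V_D$. Nothing is required outside $V_D$. For such $u$,
$$|u_x|\le|(Hu)_x|/|z|\qquad(x\in V_D).\tag{2}$$

For finite $D$, let $\partial D=\{x\notin V_D:k_D(x)>0\}$ and $a_D(x)=\sum_{y\in V_D}H_{xy}u_y$. Define the boundary data and the **flux** of $u$ by
$$\tau_Du=\Big(\sqrt{k_D(x)}\,u_x,\ \frac{a_D(x)}{\sqrt{k_D(x)}}\Big)_{x\in\partial D},\qquad B_D(u)=\sum_{x\in\partial D}\Big(k_D(x)|u_x|^2-\frac{|a_D(x)|^2}{k_D(x)}\Big).$$
Thus $|B_D(u)|\le\|\tau_Du\|^2$.

The **defect** $N(D)$ is the largest dimension of a space of functions solving on $D$ on which $B_D$ is negative definite. It is at most $|\partial D|$. It depends only on the background in $D^+$ and the coins in $D$.

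**Lemma 5 (gluing).** Let the finite set $D$ be the disjoint union of pairwise non-adjacent sets $C_1,\dots,C_n$ and a set $F$ of clean cells. For every $u\in\mathbb C^V$,
$$B_D(u)\ge\sum_iB_{C_i}(u)+\theta\|Hu\|_F^2-2\sum_{x\in V_F}|u_x|\,|(Hu-zu)_x|.\tag{3}$$
If $C_1^+\subset D$, one may add $\theta\|\tau_{C_1}u\|^2$ to the right side.

*Proof.* Write $k_i=k_{C_i}$ and $a_i=a_{C_i}$, with the convention $0/0=0$. For $y\in\partial D$ we have $k_D(y)=\sum_ik_i(y)+k_F(y)$, and Cauchy–Schwarz gives
$$\frac{|a_D(y)|^2}{k_D(y)}\le\sum_i\frac{|a_i(y)|^2}{k_i(y)}+\sum_{x\in V_F,\,x\sim y}|u_x|^2.$$
Since $\partial C_i\subset V_F\cup\partial D$, it follows that $B_D-\sum_iB_{C_i}\ge X$, where
$$X=\sum_{x\in V_F}\Big[\sum_i\Big(\frac{|a_i(x)|^2}{k_i(x)}-k_i(x)|u_x|^2\Big)+\sum_{y\sim x,\ y\notin V_D}\big(|u_y|^2-|u_x|^2\big)\Big].$$
By antisymmetry, we may add any symmetric family of pairs $x,y\in V_F$ to the last sum without changing $X$. We do this in two ways.

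First add all pairs of neighbours in $V_F$. This gives
$$X\ge\sum_{x\in V_F}e_x-K\|u\|_F^2,\qquad e_x:=\sum_i\frac{|a_i(x)|^2}{k_i(x)}+\sum_{y\sim x,\ y\notin V_{D\setminus F}}|u_y|^2.\tag{4}$$

Next add only the pairs of neighbours that lie in different cells. Use
$$|a|^2/k\ge2\operatorname{Re}(\bar u_xa)-k|u_x|^2,\qquad |u_y|^2\ge2\operatorname{Re}(\bar u_xH_{xy}u_y)-|u_x|^2,$$
and then (1). This gives
$$X\ge2\sum_{v\in F}\sum_{x\in V_v}\Big[\operatorname{Re}\,\bar u_x\sum_{y\notin V_v}H_{xy}u_y-k_{\{v\}^c}(x)|u_x|^2\Big]\ge\frac2K\|u\|_F^2-2\sum_{x\in V_F}|u_x|\,|(Hu-zu)_x|.\tag{5}$$

Average (4) and (5) with weights $1/(2K^2)$ and $1-1/(2K^2)$. We find that $X$ is at least $\mathcal E/(2K^2)$ minus the error term in (3), where
$$\mathcal E=\sum_{x\in V_F}(e_x+K|u_x|^2).$$
Cauchy–Schwarz gives $|(Hu)_x|^2\le(K+1)(e_x+|u_x|^2)$, so $\|Hu\|_F^2\le(K+1)\mathcal E$. If $C_1^+\subset D$, then $\partial C_1\subset V_F$, so $\|\tau_{C_1}u\|^2\le\mathcal E$. Finally, $(K+2)\theta\le1/(2K^2)$. ∎

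The error term in (3) vanishes when $u$ solves on $F$. Within the space of functions solving on $D$, each $B_{C_i}$ is nonnegative on a subspace of codimension at most $N(C_i)$. So, in the setting of Lemma 5,
$$N(D)\le\sum_iN(C_i).\tag{6}$$

**Lemma 6.** Suppose that $u$ and $u'$ solve on a finite set $D$ for two coin configurations that differ only at $y\in V_D$. Then
$$|(Hu)_y(Hu')_y|\le2|z|\,\|\tau_Du\|\,\|\tau_Du'\|.$$

*Proof.* Green's identity reads
$$\sum_{x\in V_D}\big(\bar u_x(Hu')_x-\overline{(Hu)_x}u'_x\big)=\sum_{x\in\partial D}\big(\overline{a_D(x)}u_x'-\bar u_xa'_D(x)\big).$$
The right side has modulus at most $\|\tau_Du\|\|\tau_Du'\|$. Applied to the pair $(u,u)$, the identity gives $2|\operatorname{Im}z|\,\|u\|_D^2\le\|\tau_Du\|^2$, and likewise for $u'$.

For the pair $(u,u')$, the left side equals
$$(z-\bar z)\sum_{x\in V_D}\bar u_xu_x'+\bar u_y(Hu'-zu')_y-\overline{(Hu-zu)_y}\,u'_y.$$
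By the bounds just obtained, the first term has modulus at most $\|\tau_Du\|\|\tau_Du'\|$. One of the other two terms vanishes, and the remaining one has modulus $|(Hu)_y(Hu')_y|/|z|$. ∎

### Clusters and blocks

Let $U$ be a finite set containing all dirty cells. Its **clusters** are its components when cells at distance at most $2$ are joined. A cluster is **active** if its defect is positive.

The sets $C^+$, for clusters $C$, are connected and pairwise disjoint. Together with the single cells outside $U^+$, they partition $\mathbb Z^d$ into **blocks**. Call a set *whole* if it contains every cluster that it meets.

If $C$ is a cluster or a block, put $C^{[0]}=C$, and let $C^{[j+1]}$ be the union of the blocks that meet $(C^{[j]})^+$.

Let $\Gamma(D)$ be the set of cells on either side of the boundary of $D$, that is, $\Gamma(D)=D^+\cap(D^c)^+$. If $D$ is a union of blocks, then $\Gamma(D)\cap U=\emptyset$. Summing over the edges that leave $V_D$ then gives
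$$\|\tau_Du\|^2\le K\|u\|^2_{\Gamma(D)}.\tag{7}$$

**Lemma 7 (decay).** Let $C$ be a cluster or a block. Let $D\supset C^{[j]}$ be finite and whole, and suppose that all clusters in $D\setminus C$ are inactive. If $u$ solves on $D\setminus C$ and $B_D(u)\le0$, then
$$\theta\,\|Hu\|^2_{D\setminus(U\cup C^{[j]})}\le e^{-\theta j}\|\tau_Cu\|^2.$$

*Proof.* Put $b_i=-B_{C^{[i]}}(u)$. A cluster in $D\setminus C^{[i]}$ is not adjacent to $C^{[i]}$, and its flux is nonnegative. For $i<j$, Lemma 5 applied to $C^{[i]}\subset C^{[i+1]}$ therefore gives
$$b_{i+1}\le b_i-\theta\|\tau_{C^{[i]}}u\|^2\le(1-\theta)b_i.$$
Applied to $C^{[j]}\subset D$, it bounds the left side of the claim by $b_j$. Finally, $b_0\le\|\tau_Cu\|^2$. ∎

## 4. Growth lowers the defect

**Lemma 8.** Fix the background, the set $U$, and the coins in $U$. Let $C$ be an active cluster, and suppose that $e^{\theta s}\ge K^{16}|\partial C|$. Let $D\supset C^{[s]}$ be a finite whole set whose other clusters are inactive. Then, with respect to the remaining coins,
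$$\mathbb P\big(N(D)<N(C)\big)\ge K^{-7}.$$

*Proof.* Put $n=N(C)$, $b=|\partial C|$ and $D'=C^{[s-1]}$. Put also
$$\epsilon=K^5e^{-\theta(s-2)},\qquad\delta=\frac1{4K^3\sqrt b}.$$
The hypothesis gives $s\ge3$ and $15\epsilon<\theta\delta^2$.

By (6), $N(D)\le n$. Call a configuration $\sigma$ of the remaining coins *stuck* if $N(D)=n$. For stuck $\sigma$, choose an $n$-dimensional space $W_\sigma$ of functions solving on $D$ on which $B_D$ is negative definite. For nonzero $u\in W_\sigma$, Lemma 5 gives
$$B_C(u)<-\theta\|\tau_Cu\|^2.\tag{8}$$
In particular, $\tau_C$ is injective on $W_\sigma$. Since $\Gamma(D')\subset D\setminus(U\cup C^{[s-2]})$, it follows from (7), (2) and Lemma 7 that
$$\|\tau_{D'}u\|^2\le\epsilon|z|^{-2}\|\tau_Cu\|^2\qquad(u\in W_\sigma).\tag{9}$$

**Step 1: one flip suffices.** Let $\sigma$ be stuck, and let $y\in V_{D'\setminus U}$. Suppose that $|(Hu)_y|\ge\delta\|\tau_Cu\|$ for some nonzero $u\in W_\sigma$. We claim that the configuration $\sigma^y$, obtained by flipping the coin at $y$, is not stuck.

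Suppose that it is. Take $u_1\in\mathbb Cu$ and $u_2\in W_{\sigma^y}$, not both zero. Put $X_i=\|\tau_Cu_i\|$ and $h_i=(Hu_i)_y$. Then $X_1+X_2>0$ and $|h_1|\ge\delta X_1$. Lemma 6 on $D'$ and (9) give
$$|h_1h_2|\le2\epsilon X_1X_2.$$

The sum $\tilde u=u_1+u_2$ satisfies the equations at every vertex of $V_{D'}$ except $y$. At $y$,
$$|\tilde u_y|\,|(H\tilde u-z\tilde u)_y|=|h_1h_2|/|z|.$$
Apply Lemma 5 to $C\subset D'$, and drop the nonnegative fluxes of the other clusters:
$$\begin{aligned}B_C(\tilde u)&\le\|\tau_{D'}\tilde u\|^2-\theta\|\tau_C\tilde u\|^2-\theta|h_1+h_2|^2+2|h_1h_2|\\&\le\epsilon(X_1+X_2)^2-\theta(X_1-X_2)^2-\theta\delta^2X_1^2+8\epsilon X_1X_2\\&\le(3\epsilon-\theta\delta^2/5)(X_1+X_2)^2<0.\end{aligned}$$
The last line uses $(X_1+X_2)^2\le5\big((X_1-X_2)^2+X_1^2\big)$.

So the sums $u_1+u_2$ form an $(n+1)$-dimensional space of functions solving on $C$, and $B_C$ is negative definite on it. This contradicts $N(C)=n$.

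**Step 2: the place to flip can be guessed in advance.** Let $\mathcal L=\{\tau_Cu:u\text{ solves on }C\}\subset(\mathbb C^2)^{\partial C}$. The flux is a Hermitian form of norm at most $1$ on $\mathcal L$. Let $P$ be the orthogonal projection onto its negative spectral subspace, which has dimension $n$.

Fix a unit vector $\phi$ in the range of $P$, and put $\pi(x)=|\phi(x)|^2$. This probability measure on $\partial C$ **does not depend on $\sigma$**.

Let $\sigma$ be stuck. By (8), every $u\in W_\sigma$ satisfies
$$\|P\tau_Cu\|^2\ge-B_C(u)\ge\theta\|\tau_Cu\|^2.$$
So $P\tau_C$ maps $W_\sigma$ bijectively onto the range of $P$. The preimage $u$ of $\phi$ satisfies $\langle\phi,\tau_Cu\rangle=1$ and $\|\tau_Cu\|\le K^2$. Let
$$Z_\sigma=\{x\in\partial C:|\tau_Cu(x)|\ge1/(2\sqrt b)\}.$$
By Cauchy–Schwarz, $1\le K^2\pi(Z_\sigma)^{1/2}+\frac12$. Hence $\pi(Z_\sigma)\ge\theta/4$.

For $x\in\partial C$, let $Y(x)$ consist of $x$ and its neighbours outside $V_C$. Their cells are within distance $2$ of $C$, so $Y(x)\subset V_{D'\setminus U}$. Also $|Y(x)|\le K+1$. From $a_C(x)=(Hu)_x-\sum_{y\in Y(x)}H_{xy}u_y$ and (2), we get
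$$|\tau_Cu(x)|\le2K\max_{y\in Y(x)}|(Hu)_y|.$$
So for every $x\in Z_\sigma$, some $y\in Y(x)$ satisfies the hypothesis of Step 1.

**Step 3: counting.** A flip changes the probability of a configuration by a factor of at most $K$. Therefore
$$\frac\theta4\,\mathbb P(\text{stuck})\le\sum_{x\in\partial C}\pi(x)\sum_{y\in Y(x)}\mathbb P(\sigma^y\text{ is not stuck})\le K(K+1)\,\mathbb P(\text{not stuck}).$$
This gives $\mathbb P(\text{not stuck})\ge K^{-7}$. ∎

## 5. Removing all defects

Call $U$ **$r$-sparse at $v$** if every path from $v$ with $n\ge r$ cells has at most $n/4$ cells in $U^+$.

**Proposition 9.** There are $\kappa=\kappa(d)\in(0,\frac12)$ and $r_0=r_0(d,K)$ with the following property. For every finite system and every $z$ with $\operatorname{Re}z\ge E_0$, there is a random finite set $U$ that contains all dirty cells, has no active cluster, and satisfies
$$\mathbb P(U\text{ is not }r\text{-sparse at }v)\le e^{-r^\kappa}\qquad(v\in\mathbb Z^d,\ r\ge r_0).$$

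### 5.1 The growth process

Put $\alpha=4d+10$, $\ell_0=K^8$ and $\ell_{k+1}=\ell_k^\alpha$. Start with the set $U_0$ of dirty cells. Phase $k\ge0$ turns $U_k$ into $U_{k+1}$. In that phase, write
$$\ell=\ell_k,\qquad L=\ell_{k+1},\qquad M=\ell^{2d+2},\qquad T=M\ell^3=\sqrt L.$$
The phase repeats the following step $T$ times:

> Add to the current set, simultaneously, $C^{[\ell]}$ for every active cluster $C$ with $\operatorname{diam}C^{[\ell]}\le L$.

A cell is **$0$-bad** if it is dirty. For $k\ge1$, it is **$k$-bad** if it lies in a cluster of $U_k$ that is active or has diameter greater than $\ell_k$. We record four facts.

**(a) Unused coins remain independent.** Whether the process follows a given history up to a set $U$ depends only on the background and the coins in $U$. Given these data, the next set is determined, and the other coins are independent with their original law.

**(b) Growth stays near bad cells.** By (6), an active cluster contains an active cluster from every earlier time. So each cell added in phase $k$ lies in a connected set $C^{[\ell]}$ of diameter at most $L$ that contains a $k$-bad cell.

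**(c) Badness is local.** Whether $v$ is added in a given step depends only on the current set, background and coins within distance $L+2$ of $v$. A phase has $\sqrt L$ steps. By induction, the event that $v$ is $k$-bad depends only on the background and coins within distance $\ell_k^2$ of $v$.

**(d) The process stops.** An active cluster has $\partial C\ne\emptyset$, so every step that changes the set adds a nonempty cell. The system is finite, so the sets stabilize at a finite set $U$. For large $k$, every cluster $C$ of $U$ satisfies
$$\operatorname{diam}C^{[\ell_k]}\le\operatorname{diam}U+2\ell_k\le\ell_{k+1}.$$
Hence $U$ has no active cluster.

### 5.2 Bad cells are rare

**Lemma 10.** Let $p_k=\sup_v\mathbb P(v\text{ is }k\text{-bad})$. For all $k\ge0$,
$$p_k\le\ell_{k+1}^{-(d+2)^2},\qquad p_{k+1}\le e^{-\ell_k/2}.$$

*Proof.* For $k=0$, the first bound is the hypothesis of Theorem 4. The second bound for $k$ implies the first for $k+1$. So we assume the first bound and prove the second.

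*Isolating a few bad cells.* Fix $v$. If $\Lambda_{L^2}(v)$ contains more than $M$ cells that are $k$-bad, then $\ell$ of them are at mutual distance greater than $2\ell^2$. By (c), this has probability at most $((3L^2)^dp_k)^\ell\le e^{-\ell}$.

Suppose that this does not happen. By pigeonhole, there is $r\ge0$ such that no $k$-bad cell $w$ satisfies $r<|w-v|\le r+4L$. Let $S$ be the set of $k$-bad cells in $\Lambda_r(v)$. It is a union of clusters of $U_k$, and $|S|\le M$. At any time in phase $k$, call a cluster *special* if it meets $S$.

By (b), every cell of $\Lambda_{r+3L}(v)$ added during the phase belongs to a special cluster. It follows that:

> $(*)$ A non-special cluster that meets $\Lambda_{r+2L}(v)$ is inactive and has diameter at most $\ell$.

Indeed, such a cluster contains a cluster of $U_k$ that meets $\Lambda_{r+2L}(v)$ and is not bad. It cannot be larger than that cluster, since it would then contain an added cell of $\Lambda_{r+3L}(v)$.

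*Special clusters stay small.* Suppose that after $t\le T$ steps all special clusters lie within distance $3t\ell^2$ of $S$. This holds for $t=0$. By $(*)$ and induction on $j\le\ell$, for special $C$ the set $C^{[j]}$ lies within distance $3t\ell^2+j(\ell+3)$ of $S$. In the next step, a special cluster may also absorb non-special clusters within distance $2$ of the added cells. This adds at most $\ell+2$ to the distance, so the supposition holds for $t+1$.

Thus, for special $C$, the connected set $C^{[\ell]}$ is always covered by $M$ cubes of radius $3(T+1)\ell^2$. Its diameter is at most $7MT\ell^2\le L$. In particular, every active special cluster grows at every step.

*The defects disappear.* Let
$$\Psi=\sum_{C\text{ special}}(N(C)+1).$$
Initially $\Psi\le M(3^dK+1)\le M\ell$. By (6) and $(*)$, it never increases.

Suppose that there is an active special cluster $C$. By (a), the cluster $D\supset C^{[\ell]}$ after the next step is already determined. If $D$ contains a second special cluster, then $\Psi$ decreases. Otherwise Lemma 8 applies with $s=\ell$, because $\theta\ell\ge\sqrt\ell$ and $|\partial C|\le K(L+1)^d$. In either case, $\Psi$ decreases with conditional probability at least $K^{-7}\ge1/\ell$.

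Divide the phase into $M\ell$ runs of $\ell^2$ steps. If an active special cluster remains at the end, then one existed throughout, and $\Psi$ was constant during some run. This has probability at most $M\ell e^{-\ell}$. If none remains, then $v$ is not $(k+1)$-bad. Hence
$$p_{k+1}\le(1+M\ell)e^{-\ell}\le e^{-\ell/2}.\qquad∎$$

### 5.3 Proof of Proposition 9

Take the final set $U$ from (d). Suppose that a path from $v$ with $n$ cells has more than $n/4$ cells in $U^+$. Since $\sum_k1/\ell_{k+1}<\frac14$, (b) shows that for some $k$, with $L=\ell_{k+1}$, at least $n/L$ cells of the path are within distance $L+1$ of a $k$-bad cell. Put $R=L^{d+3}$.

*Scales with $R>\sqrt n$.* There is then a $k$-bad cell within distance $2R^2$ of $v$. This has probability at most $(5R^2)^dp_k$. For large $n$ these scales have $k\ge1$, so $p_k\le\exp(-\frac12L^{1/\alpha^2})$. Their total contribution is at most $e^{-n^c}$, for some $c=c(d)>0$.

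*Scales with $R\le\sqrt n$.* Record every $R$-th cell of the path. There are at most $(3R)^{2dn/R}$ possible records. The cubes of radius $2R$ about the recorded cells contain at most $nR^d$ cells. They include all $k$-bad cells within distance $L+1$ of the path.

Among those bad cells, choose a maximal family at mutual distance greater than $2\ell_k^2$. The cubes of radius $2L$ about its members cover at least $n/L$ cells, so the family has at least $j=\lceil n/L^{d+2}\rceil$ members. By (c) and Lemma 10, the probability is at most
$$(3R)^{2dn/R}\binom{nR^d}{j}p_k^j\le e^j\big(eR^dL^{d+2}p_k\big)^j\le e^{-j}\le e^{-\sqrt n}.$$
There are at most $n$ such scales.

Summing $e^{-n^c}+ne^{-\sqrt n}$ over $n\ge r$ proves the proposition. ∎

## 6. Locality of the resolvent

For non-real $z$, put $R_z(t)=\operatorname{Im}z/(t-z)$. We return to the original, possibly infinite, system.

**Proposition 11.** For all $r$ sufficiently large in terms of $d$ and $K$, all $v$, and all non-real $z$ with $\operatorname{Re}z\ge E_0$,
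$$\mathbb P\Big(\big\|\big(R_z(A)-R_z(A_{\Lambda_{3r}(v)})\big)\chi_v\big\|>e^{-\theta r/5}\Big)\le2e^{-r^\kappa}.$$

*Proof.* Put $\Lambda=\Lambda_{3r}(v)$ and $\eta=|\operatorname{Im}z|$. By strong resolvent convergence and Fatou's lemma, we may replace $A$ by $A_{\Lambda'}$ for a finite set $\Lambda'\supset\Lambda$.

Let $G,G'$ be the resolvents of $A_\Lambda,A_{\Lambda'}$ at $z$. Let $U,U'$ be the sets given by Proposition 9 for these two systems. We prove the bound whenever both sets are $r$-sparse at $v$. Functions are extended by zero to closed vertices.

**An a priori bound.** Let $D$ be a very large cube, so that $B_D=0$, and let $F=D\setminus U$. Let $g=\chi_Fg$ and $u=Gg$. Then $u$ solves on every cluster, so Lemma 5 gives
$$\theta\|Hu\|_F^2\le2\|u\|_F\|g\|.$$
Also $\|u\|_F\le\|Hu\|_F+\|g\|$. Together these give $\|u\|_F\le5\|g\|/\theta$. Since $\eta\|u\|^2=|\operatorname{Im}\langle g,u\rangle|$ and $G$ is normal,
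$$\|\chi_FG\|^2=\|G\chi_F\|^2\le\frac5{\theta\eta}.\tag{10}$$
The same holds for $G'$, with $U'$ in place of $U$.

**Decay.** Now let $\phi=\chi_v\phi$ be a unit vector, and let $u=G\phi$. Let $C$ be the block containing $v$, with respect to $U$, and put $j=\lfloor r/2\rfloor$.

Every cell of $C^{[j]}$ is joined to $v$ by a path with at most $j+1$ cells outside $U^+$. Sparseness therefore gives $C^{[j]}\subset\Lambda_{r-1}(v)$. By (2), Lemma 7, (7) and (10),
$$\|u\|^2_{F\setminus\Lambda_{r-1}(v)}\le\theta^{-1}e^{-\theta j}K\|u\|_F^2\le\frac{5K}{\theta^2\eta}e^{-\theta j}.\tag{11}$$

**A common cut.** Let $S$ be the smallest set that contains $\Lambda_r(v)$ and does not separate any cell of $U\cup U'$ from an adjacent cell. Then $\Gamma(S)$ avoids $U$, $U'$ and $\Lambda_{r-1}(v)$.

Each cell of $S$ is joined to $v$ by a path whose cells, apart from the first $r+1$, lie in $(U\cup U')^+$. By sparseness, this path has at most $2r+2$ cells. Hence $S^+\subset\Lambda$, and
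$$(A_{\Lambda'}-z)\chi_Su=(A_\Lambda-z)\chi_Su=\phi+g,\qquad g:=[A_\Lambda,\chi_S]u.$$
Here $g$ is supported in $\Gamma(S)$, and $\|g\|\le K\|u\|_{\Gamma(S)}$.

It follows that $(G'-G)\phi=(G-G')g$. By (10) for both systems and (11),
$$\eta\|(G'-G)\phi\|\le10K^8e^{-\theta j/2}\le e^{-\theta r/5}.\qquad∎$$

## 7. Proof of Theorem 4

We cut the energy axis into single points and sets of small expected spectral mass. All their spectral projections turn out to be local. A single point then cannot connect distant cells. A set of small mass is unlikely to contain eigenvalues of two independent boxes.

Let $I=[E_0+1/K,\infty)$. Fix $v,w$ with $r=\lfloor(|v-w|-1)/6\rfloor$ large in terms of $d$ and $K$. For $o\in\{v,w\}$, write $A_o=A_{\Lambda_{3r}(o)}$. These two matrices are independent. For bounded Borel $\varphi$, define the seminorm
$$\Delta(\varphi)=\max_{o\in\{v,w\}}\|(\varphi(A)-\varphi(A_o))\chi_o\|.$$
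In this section put
$$\epsilon=e^{-\theta r/5},\qquad M=\lfloor e^{r^\kappa/7}\rfloor,\qquad n=rM^3.$$

Proposition 11 gives $\mathbb P(\Delta(R_z)>\epsilon)\le4M^{-7}$. As $\eta\downarrow0$, the functions $R_{t+i\eta}$ converge boundedly and pointwise to $i1_{\{t\}}$. By Fatou's lemma, the same probability bound holds for $\Delta(1_{\{t\}})$, for every $t\ge E_0$.

### 7.1 A deterministic partition

Let $\nu(X)$ be the expected number of eigenvalues of $A_v\oplus A_w$ in $X$. Its total mass is at most $\nu_0=2K(6r+1)^d$.

Choose a set $\mathcal T$ of at most $M^2$ points
$$E_0+\tfrac1{2K}=t_0<t_1<\dots<t_{\max}=E_0+2e^r$$
such that each open *gap* $(t_i,t_{i+1})$ has $\nu$-mass at most $1/M$ and length at most $(t_i-E_0)/10$. The $1/M$-quantiles of $\nu$, together with a geometric progression, achieve this with $\nu_0M+O(r)$ points.

Let $\rho_i$ be the smallest integer power of $2$ that is at least $t_{i+1}-t_i$. For a shift $\varsigma$, let $Z$ be the set of points within distance $M^{-3}\rho_i$ of the grid $\varsigma+\rho_i\mathbb Z$ for some $i$. For $\varsigma$ uniform in $[0,\max_i\rho_i]$, the mean of $\nu(Z)$ is at most $2\nu_0/M$. Fix a shift with $\nu(Z)\le2\nu_0/M$.

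For each $i$, take the one or two half-open intervals of the grid $\varsigma+\rho_i\mathbb Z$ that meet the $i$-th gap. They lie in $E_0+[0.8,1.3]\cdot(t_i-E_0)$. Let $\mathcal J$ be the family of all these intervals. It has at most $2M^2$ members, and any two are nested or disjoint. Put
$$X_J=J\setminus\Big(\mathcal T\cup\bigcup_{J'\in\mathcal J,\ J'\subsetneq J}J'\Big).$$

Call $J$ *relevant* if it meets $I_0=[E_0+1/K,\,E_0+e^r]$. A relevant interval lies in $[t_0,t_{\max}]$. The sets $X_J$ are disjoint, and the relevant ones cover $I_0\setminus\mathcal T$.

A gap with $\rho_i<|J|$ is covered by members of $\mathcal J$ shorter than $J$, so it misses $X_J$. Every other gap is longer than $|J|/2$, and $J$ meets at most three such gaps. Therefore
$$\nu(X_J)\le3/M\qquad\text{for relevant }J.\tag{12}$$

### 7.2 The projections are local

For $J\in\mathcal J$ with centre $c$ and half-length $h$, let
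$$\varphi_J(t)=\frac1{1+((t-c)/h)^{2n}}.$$
This function has $2n$ simple poles $z$. Each has $\operatorname{Re}z\ge E_0$, $|\operatorname{Im}z|\ge h/n$, and a residue of modulus $h/(2n)$. So $\varphi_J=\sum_zc_zR_z$ with $|c_z|\le\frac12$. Moreover,
$$|1_J-\varphi_J|=\min(\varphi_J,1-\varphi_J),$$
and this is at most $e^{-r}\le\epsilon$ outside $Z$.

Except with probability $O(\nu_0/M)$, all of the following hold.

1. $\Delta(R_z)\le\epsilon$ at every pole $z$ of every $\varphi_J$, and $\Delta(1_{\{t\}})\le\epsilon$ for every $t\in\mathcal T$. These are $O(rM^5)$ conditions.
2. Neither $A_v$ nor $A_w$ has an eigenvalue in $Z$.
3. No relevant $X_J$ contains eigenvalues of both $A_v$ and $A_w$. By independence and (12), this fails with probability at most $\sum_{J\text{ relevant}}\nu(X_J)^2\le3\nu_0/M$.
4. $|V_{\{v\}^+}|\le M$, so that $\|A\chi_v\|\le M$.

Assume these four statements. By the first, $\Delta(\varphi_J)\le n\epsilon\le1$. For a unit vector $\phi=\chi_o\phi$,
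$$\|(1_J-\varphi_J)(A)\phi\|^2\le\langle\varphi_J(A)\phi,\ \phi-\varphi_J(A)\phi\rangle\le2n\epsilon+\epsilon.$$
The last inequality replaces $A$ by $A_o$ and uses the second statement. Hence $\Delta(1_J)\le4\sqrt{n\epsilon}$.

Each $1_{X_J}$ is a signed sum of at most $3M^2$ indicators of intervals in $\mathcal J$ and points in $\mathcal T$. Thus
$$\Delta(1_{X_J})\le12M^2\sqrt{n\epsilon}.$$

### 7.3 Conclusion

Let $|\varphi|\le1_I$. We split $\chi_w\varphi(A)\chi_v$ according to the partition.

* A point $t\in\mathcal T$ contributes at most $\epsilon$, because $\chi_w1_{\{t\}}(A_v)\chi_v=0$.
* A relevant set $X_J$ contributes at most $\min_o\|1_{X_J}(A)\chi_o\|$. By the third statement, one of the projections $1_{X_J}(A_o)$ is zero. So the contribution is at most $\Delta(1_{X_J})$.
* Energies above $E_0+e^r$ contribute at most $e^{-r}\|A\chi_v\|\le Me^{-r}$.

Since $\log M=o(r)$, we obtain
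$$Q_I(v,w)\le M^2\epsilon+24M^4\sqrt{n\epsilon}+Me^{-r}\le e^{-\theta|v-w|/80},$$
except with probability $O(\nu_0/M)$. This proves (L2) with $m=\theta/80$ and $\beta=\kappa/2$. Small distances are absorbed into $C$.

By Borel–Cantelli, almost surely each $v$ has a constant $C_v$ such that $Q_I(v,w)\le C_ve^{-m|v-w|}$ for all $w$. For every open vertex $x$, the orbit $\{e^{-itA}1_I(A)\delta_x:t\in\mathbb R\}$ is then relatively compact. A vector with relatively compact orbit lies in the closed span of the eigenvectors, by the RAGE theorem. So the spectrum in $I$ is pure point.

For each eigenvalue $\lambda\in I$, the vectors $1_{\{\lambda\}}(A)\delta_x$ span a dense subspace of the eigenspace, and each decays at rate $m$. Gram–Schmidt turns them into an orthonormal basis with the same decay rate. This proves (L1), and Theorem 4. ∎

## References

1. M. Aizenman, S. Molchanov, *Localization at large disorder and at extreme energies: an elementary derivation*, Comm. Math. Phys. 157 (1993).
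2. J. Alt, R. Ducatez, A. Knowles, *Localized phase for the Erdős–Rényi graph*, Comm. Math. Phys. 405 (2024).
3. S. Becker, I. Oltman, *Quantum percolation conjecture on regular trees*, arXiv:2609.38017.
4. C. Bordenave, *Eigenvalues of Euclidean random matrices*, Random Structures Algorithms 33 (2008).
5. C. Bordenave, A. Sen, B. Virág, *Mean quantum percolation*, J. Eur. Math. Soc. 19 (2017).
6. J. Bourgain, C. Kenig, *On localization in the continuous Anderson–Bernoulli model in higher dimension*, Invent. Math. 161 (2005).
7. J. T. Chayes, L. Chayes, J. Franz, J. Sethna, S. Trugman, *On the density of states for the quantum percolation problem*, J. Phys. A 19 (1986).
8. S. Ciliberti, T. Grigera, V. Martín-Mayor, G. Parisi, P. Verrocchio, *Anderson localization in Euclidean random matrices*, Phys. Rev. B 71 (2005).
9. J. Ding, C. Smart, *Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice*, Invent. Math. 219 (2020).
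10. H. von Dreifus, A. Klein, *A new proof of localization in the Anderson tight binding model*, Comm. Math. Phys. 124 (1989).
11. J. Fröhlich, T. Spencer, *Absence of diffusion in the Anderson tight binding model for large disorder or low energy*, Comm. Math. Phys. 88 (1983).
12. P.-G. de Gennes, P. Lafore, J. Millot, *Amas accidentels dans les solutions solides désordonnées*, J. Phys. Chem. Solids 11 (1959).
13. F. Germinet, P. Hislop, A. Klein, *Localization for Schrödinger operators with Poisson random potential*, J. Eur. Math. Soc. 9 (2007).
14. E. Hiesmayr, T. McKenzie, *The spectral edge of constant degree Erdős–Rényi graphs*, Random Structures Algorithms 66 (2025).
15. J. Imbrie, *Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder*, Rev. Math. Phys. 33 (2021).
16. S. Kirkpatrick, T. Eggarter, *Localized states of a binary alloy*, Phys. Rev. B 6 (1972).
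17. W. Kirsch, P. Müller, *Spectral properties of the Laplacian on bond-percolation graphs*, Math. Z. 252 (2006).
18. L. Li, S. Liu, L. Zhang, *Localization near the edge for the lattice Anderson–Bernoulli model in general dimension*, arXiv:2609.30209.
19. L. Li, L. Zhang, *Anderson–Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle*, Duke Math. J. 171 (2022).
20. S. Liu, Y. Shi, Z. Zhang, *Anderson localization for the hierarchical Anderson–Bernoulli model on $\mathbb Z^d$*, arXiv:2604.18989.
21. M. Mézard, G. Parisi, A. Zee, *Spectra of Euclidean random matrices*, Nuclear Phys. B 559 (1999).
22. I. Veselić, *Spectral analysis of percolation Hamiltonians*, Math. Ann. 331 (2005).
23. *The different localisation properties of the eigenmodes of the Laplacian and adjacency matrix of 2D random geometric graphs*, arXiv:2603.29611.
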